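\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\G{\Gamma}
\def\p{\partial}
\def\wt{\widetilde}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Hyperbolic manifolds which virtually embed in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every closed arithmetic hyperbolic $n$-manifold of simplest type has a finite cover which embeds smoothly in $\R^{n+2}$. For any closed, orientable, aspherical manifold with virtually compact special fundamental group, the least embedding dimension of a finite cover is determined to within two by the rational Pontryagin classes.
\end{abstract}

\section{Introduction}

Sullivan (\cite{Su}, using \cite{DS}) proved that every closed hyperbolic $n$-manifold has a stably parallelizable finite cover. By \cite{H1}, such a cover immerses in $\R^{n+1}$. This leaves the problem of finding the codimension needed to \textit{embed} a finite cover. For the standard arithmetic examples, we show that two is enough in every dimension.

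\begin{thm} \label{main}
Let $M$ be a closed arithmetic hyperbolic $n$-manifold of simplest type. Then some finite cover of $M$ embeds smoothly in $\R^{n+2}$.
\end{thm}

This comes from a statement about aspherical manifolds. Write $\bar p_i(M) \in H^{4i}(M;\Q)$ for the Pontryagin classes of the stable normal bundle, with $\bar p_0 = 1$.

\begin{thm} \label{general}
Let $M$ be a compact, smooth, aspherical $n$-manifold, $n \geq 1$, whose fundamental group is virtually compact special. Let $r$ be the largest integer with $\bar p_r(M) \neq 0$.\\
1. Some finite cover of $M$ embeds smoothly in $\R^{n+2r+3}$.\\
2. If $M$ is closed and orientable, then no finite cover of $M$ embeds smoothly in $\R^{n+2r}$.\\
3. If $r=0$, and $M$ either has non-empty boundary or is the double of a manifold along its boundary, then some finite cover of $M$ embeds smoothly in $\R^{n+2}$.
\end{thm}

It is not enough to take a cover with large injectivity radius.

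\begin{thm} \label{odd}
For every $n \geq 4$, there is a closed, orientable, arithmetic hyperbolic $n$-manifold with a tower of finite covers $M_i$, whose injectivity radii tend to infinity, such that no $M_i$ is spin. In particular, no $M_i$ is stably parallelizable, and none embeds smoothly in $\R^{n+2}$.
\end{thm}

\noindent
\textit{Remarks:}\\
1. Closed arithmetic manifolds of simplest type exist in all dimensions $n \geq 2$, and in even dimensions every arithmetic hyperbolic manifold is of this type. For $n \leq 4$, Theorem \ref{main} follows from Sullivan's theorem together with \cite{H2} and \cite{R}. For large $n$, the only earlier bounds we know are the general ones, which are close to $2n$. For example, De Sapio (\cite{D}) embeds stably parallelizable manifolds in $\R^{2n-1}$, with possible exceptions when $n \equiv 6$ (mod 8). His better bounds require simple connectivity.\\
\\
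2. By \cite{LR}, Theorem \ref{general} applies to manifolds produced by strict hyperbolization, where $r$ can be positive.\\
\\
3. Theorem \ref{main} is within one dimension of the best conceivable bound. We do not know whether $n+2$ can be replaced by $n+1$.\\
\\
4. Theorem \ref{odd} answers a question of Bustamante, Reyes and Riolo (\cite{BRR}, Section 1.1). They asked whether an orientable closed hyperbolic manifold can have a tower of finite covers, none stably parallelizable, with injectivity radius tending to infinity. Our covers need not be regular.

\section{Outline of the proof}

After passing to a cover, $M$ has a mirror, and is the double of a manifold $N$ with boundary. It then suffices to embed $N' \times D^2$ in $\R^{n+2}$ for some finite cover $N'$ of $N$. We show that arbitrarily deep covers of $N$ can be braided inside $N \times D^2$, just as covers of a circle can be braided inside a solid torus. This gives nested manifolds $W_i = N_i \times D^2$, all lying in one contractible complex. As the $W_i$ shrink their complements expand, and in the limit the complement has the mod $p$ homology of an $(n+1)$-sphere for every prime $p$. It follows that, for large $i$, the boundary of $W_i$ is framed cobordant to a sphere in the complement. Surgery then replaces the complement by a manifold, without changing $W_i$.

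The last step follows Browder's method for constructing embeddings (\cite{Br1}). Braided covers are the polynomial covers studied by Hansen (\cite{Ha}). The idea of removing torsion obstructions in finite covers goes back to \cite{DS}, and the use of reflections in the commensurator to Millson (\cite{Mi}). Theorem \ref{odd} is independent of the rest, and is proved by taking Sylow subgroups.

\section{Proof}

Manifolds and embeddings are smooth, covers are connected, and corners are rounded where necessary. All right-angled Artin groups are finitely generated.

A subgroup $G$ of a group $A$ is a \textbf{virtual retract} if there is a finite-index subgroup $A' \subset A$ containing $G$, with a retraction $\rho: A' \to G$. Say that a compact, connected manifold is \textbf{admissible} if it is aspherical and its fundamental group is a virtual retract of a right-angled Artin group. If $H$ has finite index in $G$, then $\rho^{-1}(H)$ retracts to $H$. So finite covers of admissible manifolds are admissible.

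We use two facts from group theory.\\
\\
(A) A virtually compact special group has a finite-index subgroup which is a virtual retract of a right-angled Artin group (\cite{HW1}).\\
\\
(B) If $A'$ has finite index in a right-angled Artin group, $p$ is prime, and $j>0$, then every class in $H^j(A';\Z/p)$ vanishes on some finite-index subgroup. This holds because right-angled Artin groups are good in the sense of Serre (\cite{L}; see \cite{Se}, I.2.6).\\

The conclusion of (B) passes to a virtual retract $G$: if $\rho^* x$ vanishes on $A''$, then $x$ vanishes on $A'' \cap G$.

Call a finite cover $\pi: Y' \to Y$ of a finite complex \textbf{braided} if there is a continuous function $u: Y' \to \C$ which is injective on each fiber. This notion has three basic properties.\\
\\
(i) Every component of a pullback of a braided cover is braided. Indeed, we may pull back $u$.\\
\\
(ii) A composition of braided covers is braided. Suppose $\pi': Y'' \to Y'$ is braided by $v$. By compactness, the values of $u$ on each fiber of $\pi$ are at least some fixed distance apart. So $u \circ \pi' + \epsilon v$ is injective on the fibers of $\pi \circ \pi'$ for small $\epsilon > 0$.\\
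\\
(iii) Every finite cover of a finite graph is braided. Choose distinct values over each vertex, and extend over the edges, using the fact that the space of ordered $d$-tuples of distinct points of $\C$ is path-connected.\\

If $G$ has a finite classifying space, we call a finite-index subgroup braided when the corresponding cover is braided. By (i), this does not depend on the classifying space, and preimages of braided subgroups under homomorphisms between such groups are braided. By (i) and (ii), the intersection of two braided subgroups is braided. Since conjugate subgroups define the same cover, the normal core of a braided subgroup is braided.

\begin{lem} \label{braid}
If $N$ is admissible, then every finite-index subgroup of $\pi_1 N$ contains a braided subgroup.
\end{lem}

\begin{proof}
We first prove the corresponding statement for a right-angled Artin group $A$, by induction on the number of generators. There is nothing to prove for the trivial group. Let $H \subset A$ have finite index; we may assume that $H$ is normal.

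Choose a standard generator $s$, let $A_0$ be generated by the others, and let $\psi: A \to A_0$ be the retraction which kills $s$. By induction, $H \cap A_0$ contains a subgroup $B_0$ which is braided in $A_0$. Let $B$ be the normal core of $\psi^{-1}(B_0)$ in $A$. Then $B$ is braided in $A$, and $B \cap A_0 \subset B_0 \subset H$.

Now $A$ is an HNN extension of $A_0$ with stable letter $s$. Let $T$ be its Bass--Serre tree. The vertex stabilizers for the action of $B$ on $T$ are the $A$-conjugates of $B \cap A_0$, so they all lie in $H$. They generate the kernel of the natural surjection
$$\phi: B \to \pi_1(T/B),$$
and $T/B$ is a finite graph. Therefore $H \cap B$ is the preimage under $\phi$ of a finite-index subgroup. By (iii) and (i) it is braided in $B$, and by (ii) it is braided in $A$. This completes the induction.

Finally, let $G = \pi_1 N \subset A' \subset A$, with retraction $\rho: A' \to G$, and let $H \subset G$ have finite index. Then $\rho^{-1}(H)$ has finite index in $A$, so it contains a subgroup $B$ which is braided in $A$. The group $B \cap G$ is braided in $G$ by (i), and lies in $H$.
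\end{proof}

\begin{lem} \label{tower}
If $N$ is admissible, then there is a sequence of braided covers
$$N = N_0 \leftarrow N_1 \leftarrow N_2 \leftarrow \cdots$$
such that, for every $j > 0$:\\
1. $\varinjlim H^j(N_i;\Z)$ is a $\Q$-vector space.\\
2. $\varinjlim H^j(N_i;E) = 0$ for every torsion abelian group $E$.
\end{lem}

\begin{proof}
Suppose $N_i$ has been chosen. There are only finitely many classes in the groups $H^j(N_i;\Z/p)$ with $j>0$ and $p \leq i$ prime. Since $N_i$ is admissible, (B) gives a finite cover in which they all vanish. By Lemma \ref{braid}, we may take this cover to be braided over $N_i$. Call it $N_{i+1}$.

Then $\varinjlim H^j(N_i;\Z/p) = 0$ for all primes $p$ and all $j>0$. The Bockstein sequence now shows that multiplication by $p$ is bijective on $\varinjlim H^j(N_i;\Z)$. (For $j=1$, note that the Bockstein is zero on $H^0$.) This proves the first statement. The second follows by taking the limit of the natural exact sequences
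$$0 \to H^j(N_i;\Z) \otimes E \to H^j(N_i;E) \to \mathrm{Tor}(H^{j+1}(N_i;\Z),E) \to 0.$$
\end{proof}

\begin{lem} \label{bundle}
Let $N$ be admissible, and suppose $\bar p_i(N) = 0$ for all $i>r$. Then some finite cover $N'$ carries an oriented vector bundle $\nu$ of rank $2r+1$ such that $TN' \oplus \nu$ is stably trivial. In particular, if $r=0$, then $N'$ is stably parallelizable.
\end{lem}

\begin{proof}
We may assume that $N$ is oriented. Let $P$ be the homotopy fiber of the map
$$(p_{r+1}, p_{r+2}, \ldots): BSO \to \prod_{i>r} K(\Q,4i).$$
The classifying map of the stable normal bundle of $N$ lifts to $P$, and so does the standard map $BSO(2r+1) \to BSO$.

The spaces $P$ and $BSO(2r+1)$ are simply connected. The rational homotopy of each maps isomorphically onto the part of $\pi_*(BSO) \otimes \Q$ in degrees at most $4r$. So the homotopy fiber $F$ of $BSO(2r+1) \to P$ is connected, and its homotopy groups are torsion abelian groups. By simple connectivity, this map has a Moore--Postnikov tower of principal fibrations.

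There are finitely many successive obstructions to lifting $N \to P$ to $BSO(2r+1)$, and they lie in the groups $H^{j+1}(N;\pi_j F)$. Whenever we meet one, Lemma \ref{tower} provides a finite cover in which it vanishes. We pull the partial lift back to that cover and continue.
\end{proof}

We can now construct the embedding.

\begin{lem} \label{embed}
Let $N$ be an admissible, stably parallelizable $n$-manifold, with $n \geq 4$ and $\p N \neq \emptyset$. Let $N_i$ be as in Lemma \ref{tower}. Then $N_i \times D^2$ embeds in $\R^{n+2}$ for all large $i$.
\end{lem}

\begin{proof}
Put $m = n+2$, and regard $D^2$ as the unit disk in $\C$. Let $u$ be a function braiding the cover $\pi: N_{i+1} \to N_i$. We may take $u$ to be smooth, with $|u| \leq 1/2$. For small $\epsilon>0$, the map
$$(x,w) \mapsto (\pi(x),\, u(x) + \epsilon w)$$
embeds $N_{i+1} \times D^2$ in $N_i \times D^2$. Push its image into the interior along a collar. Writing $W_i = N_i \times D^2$, we obtain $m$-manifolds
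$$W_0 \supset W_1 \supset W_2 \supset \cdots,$$
each in the interior of the preceding one. Up to homotopy, the inclusions are the covering maps. Fix a stable framing of $W_0$. It frames and orients every $W_i$.

Let $X$ be obtained from $W_0$ by attaching a cone on $N_0 \times \{1\} \subset \p W_0$. Since $W_0$ deformation retracts to $N_0 \times \{1\}$, the space $X$ is contractible. Define the \textbf{complement} of $W_i$ to be $C_i = X - \Int W_i$, so that
$$X = W_i \cup_{\p W_i} C_i, \qquad C_0 \subset C_1 \subset C_2 \subset \cdots.$$
Triangulate so that each $C_i$ is a finite subcomplex of the next, and let $C_\infty$ be their union, with the CW topology. It has dimension $m$.

Since $\p N_i \neq \emptyset$, the manifold $N_i$ has a handle decomposition with no $n$-handles. So $W_i$ has a decomposition with handles of index at most $m-3$. Dually, $W_i$ is built from a collar of $\p W_i$ by attaching handles of index at least 3. Hence $\p W_i$ is connected, and $\pi_1 \p W_i \to \pi_1 W_i$ is an isomorphism. It follows that $C_i$ is connected, and van Kampen's theorem gives $\pi_1 C_i \cong \pi_1 X = 1$.

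Contractibility of $X$, excision, and Poincar\'e duality give
\begin{equation} \label{dual}
\wt H_j(C_i) \cong H_{j+1}(X,C_i) \cong H_{j+1}(W_i,\p W_i) \cong H^{m-1-j}(N_i).
\end{equation}
The map $H_*(X,C_i) \to H_*(X,C_{i+1})$ is Poincar\'e dual to restriction from $W_i$ to $W_{i+1}$. So under (\ref{dual}), the inclusion $C_i \subset C_{i+1}$ corresponds to pullback by the covering map. By Lemma \ref{tower},
\begin{equation} \label{limit}
H_{m-1}(C_\infty) \cong \Z, \quad \textrm{and } \wt H_j(C_\infty) \textrm{ is a $\Q$-vector space for } j \neq m-1.
\end{equation}
Moreover, the class $z = [\p W_0]$ generates $H_{m-1}(C_i) \cong \Z$ for every $i \leq \infty$.

\begin{lem} \label{sphere}
There is a map $f: S^{m-1} \to C_\infty$ representing $z$. If $S^{m-1}$ and $\p W_0$ are framed as the boundaries of $D^m$ and $W_0$, then $f$ is framed bordant to the inclusion $\p W_0 \to C_\infty$.
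\end{lem}

\begin{proof}[Proof of Lemma \ref{sphere}]
The subspace $(N_0 \times \{1\}) \cup (\p N_0 \times D^2)$ of $\p W_0$ deformation retracts to $N_0 \times \{1\}$. Collapsing it, we find that
$$C_0 \simeq \frac{N_0 \times S^1}{(N_0 \times \{1\}) \cup (\p N_0 \times S^1)} = \Sigma (N_0/\p N_0).$$
The rational Hurewicz map of a simply connected suspension is onto (\cite{FHT}, Section 24). So for some integer $q>0$, the class $qz$ is represented by a sphere in $C_0$.

Choose a class in $H^{m-1}(C_\infty;\Z)$ taking the value 1 on $z$. There is a $K(\Z,m-1)$ whose $m$-skeleton is $S^{m-1}$. By cellular approximation, our class therefore gives a map $c: C_\infty \to S^{m-1}$ with $c_* z = [S^{m-1}]$. By (\ref{limit}), $c$ is an isomorphism on mod $p$ homology for every prime $p$.

Let $\Phi$ be the homotopy fiber of $c$; it is simply connected. Its reduced mod $p$ homology vanishes. Indeed, by the Serre spectral sequence, the first non-zero group $\wt H_j(\Phi;\Z/p)$ would be isomorphic to the relative group $H_{j+1}(c;\Z/p)$, which is zero. So the reduced integral homology groups of $\Phi$ are $\Q$-vector spaces. Since $\Phi$ is simply connected, its homotopy groups are $\Q$-vector spaces too (\cite{FHT}, Section 9).

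Consider the exact sequence
$$\pi_{m-1}(C_\infty) \stackrel{c_*}{\longrightarrow} \pi_{m-1}(S^{m-1}) = \Z \longrightarrow \pi_{m-2}(\Phi).$$
The image of $c_*$ contains $q$, and the last group is torsion-free. Hence $c_*$ is onto, and any preimage $f$ of $1$ represents $z$.

For the second statement, recall that the framed bordism groups $\Omega^{fr}_k$ are finite for $k>0$. By (\ref{limit}), we have $\wt H_{m-1-k}(C_\infty;\Omega^{fr}_k) = 0$ for all $k>0$. The Atiyah--Hirzebruch spectral sequence then shows that
$$\wt\Omega^{fr}_{m-1}(C_\infty) \to H_{m-1}(C_\infty)$$
is injective. Since $S^{m-1}$ and $\p W_0$ are framed boundaries, our two maps define elements of the reduced bordism group. Both are sent to $z$, so they are equal.
\end{proof}

We resume the proof of Lemma \ref{embed}. Take $f$ to be cellular. Lemma \ref{sphere} gives a compact, stably framed cobordism $V_0$ from $\p W_0$ to $S^{m-1}$, and a map $V_0 \to C_\infty$ extending the inclusion and $f$. Discard any closed components of $V_0$; what remains is connected, because $z \neq 0$. By compactness, the image lies in $C_i$ for all large $i$. Fix such an $i \geq 1$, and put
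$$C = C_i \cup_f D^m, \qquad V = (W_0 - \Int W_i) \cup V_0 \cup D^m.$$
Thus $V$ is a stably framed manifold with boundary $\p W_i$. Define $g: V \to C$ to be the inclusion on the first piece, the given map on the second, and the characteristic map of the new cell on the third. Gluing in $W_i$, we obtain
$$\hat g = id \cup g: \quad Y = W_i \cup V \longrightarrow Z = W_i \cup C.$$
Here $Y$ is a closed, stably framed $m$-manifold. The space $Z$ is $X \cup_f D^m$, so it is homotopy equivalent to $S^m$.

The complex $C$ is simply connected. Since $H_m(C_i)=0$ by (\ref{dual}), and $f$ represents a generator of $H_{m-1}(C_i)$, we have $H_m(C) = H_{m-1}(C) = 0$. So the map $H_m(Z) \to H_m(Z,C) \cong H_m(W_i,\p W_i)$ is an isomorphism. Let $[Z]$ be the class corresponding to $[W_i]$. Cap product with $[Z]$ maps the cohomology sequence of $(Z,W_i)$ to the homology sequence of $(Z,C)$. Poincar\'e duality holds for $Z$ and for $(W_i,\p W_i)$, so by the five lemma it holds, with integer coefficients, for $(C,\p W_i)$.

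The map $\hat g$ is the identity over $\Int W_i$, so it has degree one, and hence so does $g: (V,\p V) \to (C,\p W_i)$. The framing makes both of them normal maps, with respect to trivial bundles on their targets.

We now apply simply connected surgery, in the following form (\cite{Br2}, II.1). Suppose we have a degree-one normal map to an integral Poincar\'e pair $(C,C')$ of dimension $m \geq 5$, where $C$ is simply connected and the map on boundaries is a homology isomorphism. Then it is normally cobordant, relative to the boundary, to a homotopy equivalence if and only if an obstruction $\sigma$ vanishes. This obstruction is zero for odd $m$, a signature for $m \equiv 0$ (mod 4), and a Kervaire invariant for $m \equiv 2$ (mod 4). It is additive under gluing along boundaries.

By additivity, $\sigma(g) = \sigma(\hat g)$. If $m \equiv 0$ (mod 4), this is one eighth of the signature of $Y$, which is zero because $Y$ is stably parallelizable. If $m \equiv 2$ (mod 4), it is the Kervaire invariant of the framed manifold $Y$. In this case, replace $V$ by the framed connected sum $V \# Y$, and compose $g$ with the collapse $V \# Y \to V$. This replaces $Y$ by $Y \# Y$, whose Kervaire invariant is zero. So in all cases we may assume that $\sigma(g)=0$.

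We obtain a manifold $V'$ with boundary $\p W_i$, and a homotopy equivalence $V' \to C$ which is the identity on $\p W_i$. Then $W_i \cup V'$ is a closed manifold homotopy equivalent to $Z \simeq S^m$. Remove a small open disk from the interior of $V'$. Since $m \geq 6$, the $h$-cobordism theorem shows that what remains is diffeomorphic to $D^m$. It contains $W_i$, which proves Lemma \ref{embed}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
We begin with statement 2, which is clear if $r=0$. Suppose that $r>0$, and that a finite cover $M'$ embeds in $\R^{n+2r}$. Its normal bundle is oriented of rank $2r$, and has Euler class $e=0$, as for any closed oriented submanifold of Euclidean space. So $\bar p_r(M') = e^2 = 0$. This is impossible, since finite covers are injective on rational cohomology.

If $n \leq 3$, then every compact orientable $n$-manifold embeds in $\R^{n+2}$ (for $n=3$, apply \cite{H2} to the manifold or its double). So we may assume $n \geq 4$.

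For statement 1, use (A) and Lemma \ref{bundle} to find an admissible cover $M'$, and a bundle $\nu$ of rank $2r+1$ with $TM' \oplus \nu$ stably trivial. The disk bundle of $\nu$ is admissible and stably parallelizable, has non-empty boundary, and has dimension $n+2r+1$. By Lemma \ref{embed}, one of its finite covers embeds in $\R^{n+2r+3}$. The zero section of that cover is a finite cover of $M$.

For statement 3, if $\p M \neq \emptyset$, apply (A), Lemma \ref{bundle} and Lemma \ref{embed} to $M$ itself.

Otherwise $M$ is the double $DN$ of a connected manifold $N$ with non-empty boundary. Folding gives a retraction $M \to N$. So $N$ is aspherical, and there is a retraction $\theta: \pi_1 M \to \pi_1 N$. Let $G \subset \pi_1 M$ be the subgroup given by (A), and let $H = G \cap \pi_1 N$. Then $G \cap \theta^{-1}(H)$ has finite index in $G$ and retracts to $H$. So the finite cover of $N$ corresponding to $H$ is admissible. The classes $\bar p_i(N)$ vanish for $i>0$, being restrictions of those of $M$. By Lemmas \ref{bundle} and \ref{embed}, $N' \times D^2$ embeds in $\R^{n+2}$ for some finite cover $N'$ of $N$. The double $DN'$ is a finite cover of $M$, and
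$$DN' \cong \p(N' \times [-1,1]) \subset N' \times D^2 \subset \R^{n+2}.$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $M = \mathbb{H}^n/\G$. The group $\G$ is virtually compact special (\cite{BHW}, \cite{HW2}). The rational Pontryagin classes of a manifold of constant curvature vanish, by Chern--Weil theory. So by Theorem \ref{general}, it suffices to find a finite cover of $M$ which is a double.

By the definition of simplest type, $\G$ is commensurable with the group of integral isometries of a quadratic form over a totally real field $k$. The reflection $t$ in any $k$-rational hyperplane of $\mathbb{H}^n$ commensurates $\G$. So $\G_1 = \G \cap t \G t$ has finite index in $\G$, and $t$ induces an isometric involution $\tau$ of $M_1 = \mathbb{H}^n/\G_1$. The fixed set of $\tau$ has a component $S$ which is a closed, embedded, totally geodesic hypersurface, and $\tau$ acts by $-1$ on its normal bundle.

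Let $N$ be a component of the manifold obtained by cutting $M_1$ along $S$, and let $\iota: N \to M_1$ be the natural map. Map $DN$ to $M_1$ by $\iota$ on one half and by $\tau \circ \iota$ on the other. This is a local isometry of closed hyperbolic manifolds, and hence a finite cover.
\end{proof}

\begin{proof}[Proof of Theorem \ref{odd}]
By \cite{MRS}, there is a closed, orientable, arithmetic hyperbolic $n$-manifold $M$ with $w_2(M) \neq 0$. Let $G = \pi_1 M$. A finitely generated linear group in characteristic zero is virtually residually a finite $p$-group for all but finitely many primes $p$ (\cite{P}). So for some odd prime $p$, there are finite-index normal subgroups $K_0 \supset K_1 \supset \cdots$ of $G$, with trivial intersection, such that each $K_0/K_i$ is a $p$-group. (Take the lower exponent-$p$ central series of a suitable $K_0$.)

Put $G_0 = G$. For $i \geq 1$, let $G_i \subset G_{i-1}$ be the preimage of a Sylow 2-subgroup of $G_{i-1}/K_i$. The corresponding covers $M_i$ form a tower, and each has odd degree over $M$. By transfer, $w_2(M_i) \neq 0$. So $M_i$ is neither spin nor stably parallelizable. It does not embed in $\R^{n+2}$, because the normal bundle would be an oriented plane bundle with zero Euler class, and hence trivial.

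Let $\gamma \in G$ be non-trivial, and let $d = [G:K_0]$. Since $G$ is torsion-free, $\gamma^d$ is a non-trivial element of $K_0$. If $\gamma$ is conjugate into $G_i$, then the order of $\gamma^d$ in $G/K_i$ is both a power of 2 and a power of $p$, so $\gamma^d \in K_i$. This happens for only finitely many $i$. Since $G$ has only finitely many conjugacy classes with translation length below any given bound, the injectivity radius of $M_i$ tends to infinity.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHW} N. Bergeron, F. Haglund and D. T. Wise, ``Hyperplane sections in arithmetic hyperbolic manifolds'', \textit{J. London Math. Soc.} (2) \textbf{83} (2011), 431--448.

\bibitem{Br1} W. Browder, ``Embedding smooth manifolds'', \textit{Proc. Internat. Congr. Math. (Moscow, 1966)}, Mir, 1968, 712--719.

\bibitem{Br2} W. Browder, \textit{Surgery on simply-connected manifolds}, Springer, 1972.

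\bibitem{BRR} M. Bustamante, E. Reyes and S. Riolo, ``Stably tangential strict hyperbolization'', arXiv:2604.05956.

\bibitem{DS} P. Deligne and D. Sullivan, ``Fibr\'es vectoriels complexes \`a groupe structural discret'', \textit{C. R. Acad. Sci. Paris S\'er. A} \textbf{281} (1975), 1081--1083.

\bibitem{D} R. De Sapio, ``Embedding $\pi$-manifolds'', \textit{Ann. of Math.} (2) \textbf{82} (1965), 213--224.

\bibitem{FHT} Y. F\'elix, S. Halperin and J.-C. Thomas, \textit{Rational homotopy theory}, Springer, 2001.

\bibitem{HW1} F. Haglund and D. T. Wise, ``Special cube complexes'', \textit{Geom. Funct. Anal.} \textbf{17} (2008), 1551--1620.

\bibitem{HW2} F. Haglund and D. T. Wise, ``A combination theorem for special cube complexes'', \textit{Ann. of Math.} (2) \textbf{176} (2012), 1427--1482.

\bibitem{Ha} V. L. Hansen, \textit{Braids and coverings: selected topics}, Cambridge University Press, 1989.

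\bibitem{H1} M. W. Hirsch, ``Immersions of manifolds'', \textit{Trans. Amer. Math. Soc.} \textbf{93} (1959), 242--276.

\bibitem{H2} M. W. Hirsch, ``The imbedding of bounding manifolds in euclidean space'', \textit{Ann. of Math.} (2) \textbf{74} (1961), 494--497.

\bibitem{LR} J.-F. Lafont and L. Ruffoni, ``Special cubulation of strict hyperbolization'', \textit{Invent. Math.} \textbf{236} (2024), 925--997.

\bibitem{L} K. Lorensen, ``Groups with the same cohomology as their profinite completions'', \textit{J. Algebra} \textbf{320} (2008), 1704--1722.

\bibitem{MRS} B. Martelli, S. Riolo and L. Slavich, ``Compact hyperbolic manifolds without spin structures'', \textit{Geom. Topol.} \textbf{24} (2020), 2647--2674.

\bibitem{Mi} J. J. Millson, ``On the first Betti number of a constant negatively curved manifold'', \textit{Ann. of Math.} (2) \textbf{104} (1976), 235--247.

\bibitem{P} V. P. Platonov, ``A certain problem for finitely generated groups'', \textit{Dokl. Akad. Nauk BSSR} \textbf{12} (1968), 492--494.

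\bibitem{R} D. Ruberman, ``Imbedding four-manifolds and slicing links'', \textit{Math. Proc. Cambridge Philos. Soc.} \textbf{91} (1982), 107--110.

\bibitem{Se} J.-P. Serre, \textit{Galois cohomology}, Springer, 1997.

\bibitem{Su} D. Sullivan, ``Hyperbolic geometry and homeomorphisms'', \textit{Geometric topology (Athens, Ga., 1977)}, Academic Press, 1979, 543--555.

\end{thebibliography}
\end{document}
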